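# The geometric Bombieri–Lang conjecture for covers of traceless abelian varieties in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an abelian variety with no isotrivial isogeny factor over a function field of characteristic $p>0$. We prove that no separable ramified cover of $A$ has a dense set of rational points. We deduce the geometric Bombieri–Lang conjecture for all varieties finite over $A$. Over function fields of curves we also prove a gcd inequality on $A$, and Vojta's inequality for rational points on varieties generically unramified over $A$. The main tool is the auxiliary divisor construction of Noguchi–Winkelmann–Yamanoi, with $p$-descent replacing the lemma on logarithmic derivatives.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$ and $K$ a finitely generated extension of $k$. An abelian variety $A/K$ is *traceless* if no abelian variety defined over $k$ has a nonzero homomorphism to $A_{\bar K}$.

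For a projective variety $X/K$, let $\mathrm{Sp}(X)$ be the Zariski closure of the union of the images of all nonconstant rational maps from abelian varieties to $X_{\bar K}$. The geometric Bombieri–Lang conjecture predicts that $(X\setminus \mathrm{Sp}(X))(K)$ is finite, apart from contributions of varieties defined over $k$.

### Previous results

In characteristic zero, Xie and Yuan [XY] proved the conjecture for varieties finite over a traceless abelian variety. Gao [G1] removed the trace hypothesis, and recently proved gcd and abc inequalities on abelian varieties [G2]. These proofs use entire curves and Betti maps, so they are confined to characteristic zero. See the survey [X].

In characteristic $p$, the conjecture is known for curves (Samuel [Sa]), for subvarieties of abelian varieties (Hrushovski [Hr], after Abramovich–Voloch [AV]), and for varieties with ample cotangent bundle (Gillet–Rössler [GR]). Approximation to subvarieties at a fixed place was studied by Voloch [Vo] and in [Hr, §6]. To my knowledge, the case of ramified covers was open in every dimension at least two, as was the gcd inequality below.

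### New results

In all three theorems, $A/K$ is a traceless abelian variety.

**Theorem A.** *Let $X/K$ be geometrically integral and geometrically normal, and let $f:X\to A$ be finite, surjective and separable. If $X(K)$ is Zariski dense, then $f$ is étale.*

There is no restriction on $p$ or on the $p$-rank of $A$. The cover may be singular, non-Galois and wildly ramified.

**Theorem B.**

1. *Let $X\to A$ be any finite morphism. The Zariski closure of $X(K)$ in $X_{\bar K}$ is a finite union of images of abelian varieties (possibly points) under finite morphisms. In particular, $(X\setminus\mathrm{Sp}(X))(K)$ is finite.*
2. *Let $X$ be a smooth projective variety with a generically unramified morphism to $A$. If $X(K)$ is dense, then $X$ is birational to an abelian variety. In particular, $X(K)$ is not dense if $X$ is of general type and $\dim X>0$.*

Heights and truncated counting functions are recalled in §2.

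**Theorem C.** *Suppose $K/k$ has transcendence degree one. Let $\varepsilon>0$, and let $h$ denote an ample height.*

1. *If $Z\subset A$ is a closed subscheme of codimension at least two, then $h_Z(x)\le\varepsilon h(x)$ for all $x\in A(K)$ outside a finite union of translates of proper abelian subvarieties.*
2. *Let $X$ be a smooth projective variety with a generically unramified morphism to $A$, and let $D$ be an effective divisor on $X$. There is an integer $M$ such that, for all $x\in X(K)$ outside a proper closed subset,*
$$h_{K_X+D}(x)\le N_D^{(M)}(x)+\varepsilon h(x)+O(1).$$

Part 2 implies Vojta's inequality $m_S(D,x)+h_{K_X}(x)\le\varepsilon h(x)+O(1)$ for every finite set $S$ of places. Part 1 is the analogue of a conjectural inequality of Silverman over number fields [Si2].

Taking $k=\bar{\mathbb F}_p$, all three theorems apply over global function fields, for every abelian variety with no geometric isogeny factor defined over a finite field. Abelian varieties with nonzero trace are not treated here. Theorem A is false for them, as constant covers show.

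### Method

Noguchi, Winkelmann and Yamanoi [NWY, §5], extending [Y], show that an entire curve in a semi-abelian variety rarely meets a subvariety $Z$ of codimension two. Since the jets of the curve are small, one can ask a divisor of degree $m$ to have contact of order $q$ with the curve wherever the curve meets $Z$. In dimension $g$, this imposes about $qm^{g-2}$ conditions on $m^g$ unknowns, so $m=o(q)$ suffices.

In §3 we apply this idea to rational points, whose jets of order less than $q=p^n$ are controlled by their classes modulo $q$. In §4 we show that high multiplicities contribute little to the height. In §5 we deduce that rational points rarely meet the ramification divisor. Counting such intersections is also the strategy of [G1]. In §6 a Hodge index argument, in the spirit of [Bo] and [BC], replaces Kawamata's characteristic zero structure theorem.

## 2. Preliminaries

Until §7, $K=k(B)$ for a smooth projective curve $B$, and $v$ runs over $B(k)$. We assume $A$ is traceless of dimension $g>0$. Fix a very ample line bundle $L$ on $A$ and an associated height $h\ge1$. Tracelessness passes to subvarieties, quotients and isogenous varieties. A *coset* means a translate of an abelian subvariety.

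### Heights

For a closed subscheme $Z$ of a projective $K$-variety, let $\lambda_v(Z,x)\ge0$ be the intersection multiplicity at $v$ of the section $x$ with the closure of $Z$ in a fixed projective model. We use the following standard properties [Si1]. They hold up to constants $c_v$ that vanish for almost all $v$.

- The functions $\lambda_v$ are independent of the model and compatible with pullback.
- If $Z$ is defined by forms $U_j$, then $\lambda_v(Z,x)=\min_j\big(\operatorname{ord}_vU_j(x)-\deg U_j\cdot\min_l\operatorname{ord}_vx_l\big)$.
- If $Z\subset\bigcup Z_j$ as sets, then $\lambda_v(Z,x)\le c\sum_j\lambda_v(Z_j,x)$ for some $c$.

Put
$$h_Z(x)=\sum_v\lambda_v(Z,x),\qquad N^{(M)}_Z(x)=\sum_v\min(\lambda_v(Z,x),M).$$

By the Lang–Néron theorem [Co], $A(K)$ is finitely generated and its subsets of bounded height are finite. "For general $x$" means outside a proper closed subset, which may depend on all fixed data. We may thus absorb $O(1)$ into $\varepsilon h(x)$.

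A sequence is *generic* if each proper closed subset contains only finitely many of its terms. A countable dense set of points contains a generic sequence, by a diagonal argument over a countable field of definition.

### Two cited results

The first is the base change property of Chow's trace [Co].

**(T)** Let $k_1,k_2$ be algebraically closed fields, algebraically independent over a common algebraically closed subfield $k_0$. If an abelian variety over $k_1$ becomes isogenous to one defined over $k_2$, then it is isogenous to one defined over $k_0$.

The second is Hrushovski's theorem [Hr, Lemma 6.2].

**(H)** Let $\mathcal K$ be a separably closed field with $[\mathcal K:\mathcal K^p]=p$. Let $A/\mathcal K$ be traceless relative to $\bigcap_n\mathcal K^{p^n}$, and let $Z\subset A$ be closed. For some $m$, the set $Z(\mathcal K)\cap p^mA(\mathcal K)$ lies in a finite union of cosets contained in $Z$.

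This is the compactness form of the theorem that $\bigcap_mp^mA(\mathcal K)$ is one-based; see also [BBP] and, for coset-free $Z$, [PV, Lemma 3.11].

### Hasse derivatives

Fix $t\in K\setminus K^p$. The Hasse derivatives $\partial_j$ are defined by the $k$-algebra homomorphism
$$K\to K[[\tau]],\qquad u\mapsto\sum_j\partial_j(u)\tau^j,\qquad t\mapsto t+\tau.$$
For almost all $v$, the function $t-t(v)$ is a uniformizer. At these places $\partial_j\mathcal O_v\subset\mathcal O_v$, and the values $(\partial_ju)(v)$ are the Taylor coefficients of $u\in\mathcal O_v$.

Let $q=p^n$. For $j<q$, the operator $\partial_j$ is $K^q$-linear. There is a constant $c(q)$ such that, for every $v$ and all $u_j\in K^q$,
$$\min_{j<q}\operatorname{ord}_v u_j\ \ge\ \operatorname{ord}_v\Big(\sum_{j<q}t^ju_j\Big)-c(q).\tag{1}$$
Indeed, if $t$ is replaced by a uniformizer $t_v$, the summands have distinct orders modulo $q$, and $c(q)=q-1$ works. The bases $(t^j)$ and $(t_v^j)$ of $K/K^q$ differ by a fixed matrix. For almost all $v$ we can take $t_v=t-t(v)$, and then this matrix has entries in $k$.

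### Horizontal points

Transporting $A$ along the isomorphism $K\to K^q$, $u\mapsto u^q$, gives an abelian variety $A_n^\flat/K^q$. Its base change $A_n=A_n^\flat\otimes K$ is the usual Frobenius twist. Call the points of $A_n^\flat(K^q)\subset A_n(K)$ *horizontal*.

Relative Frobenius maps $A(K)$ to horizontal points, and its composite with the Verschiebung $V_n:A_n\to A$ is $[q]$. Since $A(K)/qA(K)$ is finite, we obtain:

**(D)** There are finitely many maps $\pi=a+V_n$, with $a\in A(K)$, such that each $x\in A(K)$ equals $\pi(z)$ for one of these maps and some horizontal $z$.

The operators $\partial_j$, $j<q$, act on $\mathcal O_{A_n}=\mathcal O_{A_n^\flat}\otimes_{K^q}K$ through the second factor. They define a ring homomorphism
$$\Theta=\sum_{j<q}\partial_j\tau^j:\mathcal O_{A_n}\to\mathcal O_{A_n}[\tau]/(\tau^q).$$
For horizontal $z$ and $\varphi$ regular at $z$,
$$(\partial_j\varphi)(z)=\partial_j(\varphi(z))\qquad(j<q).\tag{2}$$

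## 3. The auxiliary divisor

**Proposition 1.** *Let $Z\subset A$ have codimension at least two, and let $\varepsilon>0$. Then $N_Z^{(1)}(x)\le\varepsilon h(x)$ for general $x\in A(K)$.*

*Proof.* We may assume $Z\neq\emptyset$, so $g\ge2$. Fix $q=p^n$ and a map $\pi$ from (D). Let $W=\pi^{-1}(Z)$ as a scheme. We first show that, for $m\geq1$,
$$h^0(W,\pi^*L^m)\le c\,(\deg\pi)\,m^{g-2},\tag{3}$$
where $c$ is independent of $m$, $q$ and $\pi$.

We may check this over $\bar K$. The map $\pi$ is a torsor under a finite commutative group scheme, whose regular representation has a filtration by characters. Hence $\pi_*\mathcal O_{A_n}$ is an iterated extension of $\deg\pi$ line bundles $P\in\operatorname{Pic}^0(A)$. Each $L\otimes P^{-1}$ is a translate of $L$, so it has a section vanishing at no associated point of $Z$. Therefore
$$h^0(Z,L^m\otimes P)\le h^0(Z,L^{m+1})\le cm^{g-2}.$$
The projection formula gives (3).

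For $0\le j\le q$, let $E_j\subset H^0(A_n,\pi^*L^m)$ consist of the sections $s$ whose local expressions satisfy $\partial_is\in\mathcal I_W$ for all $i<j$. By the Leibniz rule, this condition is independent of the trivialization and defines a $K$-subspace. The same rule shows that, for $j<q$,
$$E_j\to H^0(W,\pi^*L^m),\qquad s\mapsto\partial_js|_W$$
is well defined and $K$-linear, with kernel $E_{j+1}$. Since $\dim E_0\ge(\deg\pi)m^g$, we get
$$\dim E_q\ge(\deg\pi)(m^g-cqm^{g-2}).$$
Take $m=\lfloor\sqrt{cq}\rfloor+1$ and choose $0\ne s\in E_q$.

The relations $\partial_js\in\mathcal I_W$, on a finite trivializing cover, spread out to a proper model over a dense open subset of $B$. Let $x=\pi(z)$ with $z$ horizontal and $s(z)\ne0$. Outside a finite set of places independent of $x$, the condition $\lambda_v(Z,x)>0$ implies, by (2), that the first $q$ Taylor coefficients of $s(z)$ at $v$ vanish. Thus
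$$qN_Z^{(1)}(x)\le h_{\operatorname{div}s}(z)+O(1)=mh(x)+O(1).$$
Choose $q$ with $m/q<\varepsilon/2$, and exclude the finitely many divisors $\pi(\operatorname{div}s)$. ∎

## 4. High multiplicities

Write $r^+=\max(r,0)$.

**Proposition 2.** *Let $Z\subsetneq A$ be a closed subscheme and $\varepsilon>0$. There is $M$ such that, for general $x\in A(K)$,*
$$\sum_v(\lambda_v(Z,x)-M)^+\le\varepsilon h(x).$$

### 4.1. The case $Z=\{0\}$

By adjunction, $V_n$ gives a homomorphism from $A_n^\flat$ to the Weil restriction $\operatorname{Res}_{K/K^q}A$. Let $G_n$ be its kernel and $T_n=A_n^\flat/G_n$ its image. A morphism from a $K^q$-scheme to $A_n^\flat$ factors through $G_n$ exactly when its base change to $K$ factors through $\ker V_n$. Thus $G_n$ is finite, and $V_n$ factors through an isogeny
$$\psi_n:T_n\otimes K\to A.$$

**Lemma 3.** *The degrees $\deg\psi_n$ are unbounded.*

*Proof.* The Verschiebung $A_{n+1}^\flat\otimes K^q\to A_n^\flat$ carries $G_{n+1}\otimes K^q$ into $G_n$, by the description above. It induces an isogeny $T_{n+1}\otimes K^q\to T_n$ compatible with $\psi_{n+1}$ and $\psi_n$.

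If the degrees were bounded, these isogenies would be isomorphisms for all $n\ge n_0$. Then $T=T_{n_0}\otimes K$ would descend to every $K^{p^n}$. A fixed polarization of $T$ would descend too, because homomorphisms of abelian varieties are unchanged by purely inseparable field extensions.

The corresponding point of the coarse moduli scheme would then be rational over $\bigcap_nK^{p^n}=k$. So $T_{\bar K}$ would be defined over $k$, contradicting tracelessness. ∎

Choose an integer $r>2/\varepsilon$, and then $n$ with $\deg\psi_n>r^g$. By (D), we may assume $x=\pi(z)$, where $\pi=a+\psi_n$ is fixed and $z\in T_n(K^q)$.

Embed $T_n$ in projective space over $K^q$. Write each defining form of $\pi^{-1}(0)$ as $\sum_{j<q}t^jU_j$, with the $U_j$ defined over $K^q$. All these $U_j$ together define a subscheme $Q\subset T_n$ with $Q_K\subset\pi^{-1}(0)$. By (1), there is $M$, independent of $v$ and $z$, such that
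$$\lambda_v(Q_K,z)\ge\lambda_v(\{0\},x)-M.$$

For every $K^q$-algebra $\Lambda$, the map $T_n(\Lambda)\to A(\Lambda\otimes K)$ is injective. Hence $Q(\Lambda)$ has at most one element, and $Q$ is empty or a reduced rational point. Since $h^0(\pi^*L)>r^g$, some nonzero section $s$ of $\pi^*L$ vanishes to order $r$ along $Q_K$. If $s(z)\ne0$, then
$$\sum_v(\lambda_v(\{0\},x)-M)^+\le h_{Q_K}(z)\le\frac{h(x)}r+O(1).$$
This proves Proposition 2 for $Z=\{0\}$.

### 4.2. Reduction to cosets

At a fixed place, this reduction goes back to [Hr, §6]. We need constants that are uniform in the place. Let $K^s$ be the separable closure of $K$.

**Lemma 4.** *Let $Z\subset A$ be closed. There is $n$ such that, for every $a\in A(K)$, the set $Z(K^s)\cap(a+p^nA(K^s))$ lies in a finite union of cosets defined over $K^s$ and contained in $Z$.*

In particular, $Z(K)$ lies in such a union. This is the usual Mordell–Lang theorem.

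*Proof.* Otherwise, choose a counterexample $a_n$ for each $n$. Let $\mathcal K$ be a nonprincipal ultrapower of $K^s$, and put $a=(a_n)\in A(\mathcal K)$. The field $\kappa=\bigcap_n\mathcal K^{p^n}$ is algebraically closed and does not contain $t$. So $\kappa$ and $\bar K$ are algebraically independent over $k$. By (T), applied to simple factors, $A$ is traceless relative to $\kappa$.

Applying (H) to $Z-a$ gives $m$ such that $Z(\mathcal K)\cap(a+p^mA(\mathcal K))$ lies in a finite union of cosets in $Z$. Since $A(K)/p^mA(K)$ is finite, some $n\ge m$ has $a_n\equiv a \pmod{p^mA(\mathcal K)}$. The same union therefore contains $Z(K^s)\cap(a_n+p^nA(K^s))$.

Discard the cosets containing no $K^s$-point. The remaining ones are defined over $K^s$, as are all abelian subvarieties of $A$. This contradicts the choice of $a_n$. ∎

**Lemma 5.** *Let $W\subset\mathbb P^r_K$ be a closed subscheme, and let $W^s$ be the Zariski closure of $W(K^s)$. There is $c$ such that*
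$$\lambda_v(W,y)\le c\,\lambda_v(W^s,y)+c$$
*for all $v$ and all $y\in\mathbb P^r(K)\setminus W$.*

*Proof.* Use Noetherian induction. We may assume $W$ integral. If it is geometrically reduced, then $W^s=W$.

Otherwise its homogeneous coordinate ring becomes nonreduced over $K^{1/p}$. Choose a nonzero homogeneous nilpotent $\sum_{j<p}t^{j/p}U_j$, where the $U_j$ are forms over $K$. Then $\sum_jt^jU_j^p$ vanishes on $W$, but some $U_j$ does not. So $W'=W\cap\{U_0=\dots=U_{p-1}=0\}$ is strictly smaller than $W$. Inequality (1) with $q=p$ gives
$$\lambda_v(W,y)\le p\,\lambda_v(W',y)+c.$$
Apply the induction hypothesis to $W'$. ∎

*Proof of Proposition 2.* Take $n$ from Lemma 4. We may assume $x=a+p^ny$, with $a$ fixed and $y\in A(K)$. Apply Lemma 5 to the inverse image of $Z$ under $y\mapsto a+p^ny$. We obtain a Galois-stable finite union $Y\subset Z$ of cosets with
$$\lambda_v(Z,x)\le c\,\lambda_v(Y,x)+c\quad\text{for all }v.$$

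It therefore suffices to prove the proposition for $Y$. For this we may extend $K$ finitely, and then treat each coset $b+H$ separately. That coset is the inverse image of $0$ under the surjection $A\to A/H$, $x\mapsto x-b$. The result follows from §4.1 for $A/H$, since the height of the image of $x$ is $O(h(x))$. ∎

**Corollary 6.** *Let $f:X\to A$ be a finite surjective morphism of varieties and $(x_i)$ a generic sequence in $X(K)$. Put $h_i=h(f(x_i))$. If $\Sigma_i$ are sets of places with $\#\Sigma_i=o(h_i)$, then for every proper closed subscheme $Z\subset X$,*
$$\sum_{v\in\Sigma_i}\lambda_v(Z,x_i)=o(h_i).$$

*Proof.* Replacing $Z$ by its image, we may take $X=A$. For each $\varepsilon>0$, the sum is eventually at most $M\#\Sigma_i+\varepsilon h_i$. ∎

## 5. Rational points rarely meet the ramification divisor

In §§5–6, $f:X\to A$ is a cover as in Theorem A, $(x_i)$ is a generic sequence in $X(K)$, and $h_i=h(f(x_i))\to\infty$. Let $R\subset X$ be the non-étale locus. By purity, it is a union of prime divisors.

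**Lemma 7.** *Let $\pi:A'\to A$ be an isogeny followed by a translation. Let $Y$ be the normalization of an irreducible component of $X\times_AA'$. Then $Y\to A'$ is not étale along any prime divisor lying above $R$.*

*Proof.* Since $\pi$ is flat, $Y\to X$ is surjective. Let $F_Y,F_X,F_{A'},F_A$ be the fraction fields of compatible strict henselizations at the generic point of the divisor and at its images.

The map $\pi$ is the composite of a radicial map and an étale map, so $F_{A'}/F_A$ is purely inseparable. If $Y\to A'$ were étale along the divisor, we would have $F_X\subset F_Y=F_{A'}$. As $F_X/F_A$ is separable, this forces $F_X=F_A$. Then $f$ would be étale along a component of $R$, a contradiction. ∎

**Proposition 8.** *We have $h_R(x_i)=o(h_i)$.*

*Proof.* By Corollary 6, it suffices to prove $N^{(1)}_{R_0}(x_i)=o(h_i)$ for each component $R_0$ of $R$. Choose a primitive element $\theta$ of $K(X)/K(A)$, integral over the local ring of $A$ at the generic point of $f(R_0)$. Let $\delta\neq0$ be the discriminant of its minimal polynomial.

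Fix $q=p^n$. We will prove:

**Claim.** Apart from $o(h_i)$ exceptions, every place with $\lambda_v(R_0,x_i)>0$ satisfies $\operatorname{ord}_v\delta(f(x_i))\ge q/2$.

The nonzero function $\delta(f(x_i))$ on $B$ has at most $ch_i$ zeros, counted with multiplicity, where $c$ is independent of $q$. So the claim gives $\limsup N^{(1)}_{R_0}(x_i)/h_i\le2c/q$. Letting $q\to\infty$ will finish the proof.

Split the sequence into finitely many subsequences. By (D), we may assume $f(x_i)=\pi(z_i)$, with $\pi$ fixed and $z_i$ horizontal. We may also assume that all $(x_i,z_i)$ lie on one component of $X\times_AA_n$. For large $i$, they lift to a generic sequence $y_i\in Y(K)$ on its normalization.

The homomorphism $\Theta$ extends uniquely to the dense open subset on which $Y\to A_n$ is étale. Uniqueness of infinitesimal lifting also extends (2): for $\varphi\in K(Y)$, $j<q$ and large $i$,
$$(\partial_j\varphi)(y_i)=\partial_j(\varphi(y_i)).\tag{4}$$

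Let $E\subset Y$ be one of the finitely many prime divisors above $R_0$. Let $(\mathcal O',\mathfrak m')$ be its discrete valuation ring, and $\mathcal O$ the corresponding ring on $A_n$.

We use the following observation. If $\varphi\in\mathcal O'$ (respectively $\varphi\in\mathfrak m'$), then $\varphi(y_i)$ is regular (respectively zero) at all but $o(h_i)$ of the places with $\lambda_v(E,y_i)>0$. Indeed, after spreading out, this can fail only at finitely many fixed places or where $y_i$ meets a fixed proper closed subset of $E$. That subset has image of codimension at least two in $A$, so Proposition 1 applies.

*Case 1: some $\varphi\in\mathcal O'$ has $\partial_j\varphi\notin\mathcal O'$, with $j<q$.* Then $1/\partial_j\varphi\in\mathfrak m'$. At all but $o(h_i)$ of the places where $y_i$ meets $E$, the function $\varphi(y_i)$ is regular while, by (4), its $j$-th derivative has a pole. This is impossible outside a fixed finite set of places. So $y_i$ meets $E$ at only $o(h_i)$ places.

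*Case 2: $\partial_j\mathcal O'\subset\mathcal O'$ for all $j<q$.* Then $\Theta$ extends $\tau$-linearly to an automorphism of $\mathcal O'[\tau]/(\tau^q)$ preserving $\mathcal O[\tau]/(\tau^q)$. It preserves the annihilator of the module of relative differentials. Hence
$$\mathfrak a=\operatorname{Ann}\Omega_{\mathcal O'/\mathcal O}$$
is stable under all $\partial_j$, $j<q$. By Lemma 7, $\mathfrak a\subset\mathfrak m'$.

Moreover, $\delta^2\in\mathfrak a$. To see this, note that $\theta$ generates $K(Y)/K(A_n)$ and its discriminant over $\mathcal O$ divides $\delta$. So $\delta$ multiplies the integral closure of $\mathcal O$ into $\mathcal O[\theta]$. This gives $\delta\,\Omega_{\mathcal O'/\mathcal O}\subset\mathcal O'd\theta$, and also $\delta\,d\theta=0$.

Thus $\partial_j(\delta^2)\in\mathfrak m'$ for all $j<q$. By the observation and (4), $\delta(f(x_i))^2$ vanishes to order at least $q$ at all but $o(h_i)$ of the places where $y_i$ meets $E$. This proves the claim. ∎

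## 6. The branch divisor cannot be ample

Let $D=f(R)$ be the reduced branch divisor. If $f$ is not Galois, $f^{-1}(D)$ may be much larger than $R$. So Proposition 8 does not directly bound the height with respect to $D$.

**Proposition 9.** *If $X(K)$ contains a generic sequence, then $D$ is not ample.*

*Proof.* Suppose $D$ is ample. Throughout, $x=x_i$ with $i$ large.

**Step 1: a curve and its lifts.** Let $C\subset A$ be a general complete intersection curve for $L$, with $C=A$ if $g=1$. It is smooth and generates $A$.

For each $a\in A(\bar K)$, Bertini's irreducibility theorem says that $f^{-1}(a+C)$ is geometrically irreducible for general $C$. By constructibility, we can choose one $C$ for which this holds for general $a$. After extending $K$ finitely and translating $C$, assume $0\in C(K)$.

Choose a local parameter $w\in K(C)$ at $0$. Let $\gamma(w)\in A(K[[w]])$ be the expansion of the inclusion of $C$. Since $f$ is étale at $x$, the arc $f(x)+\gamma(w)$ has a unique lift $\Phi_x(w)\in X(K[[w]])$ with $\Phi_x(0)=x$.

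Choose a morphism of projective models extending $f$. Blow up the closure of $R$, obtaining $\mathcal X\to\mathcal A$ with an effective exceptional Cartier divisor $\mathcal E$. There is a finite set $\Sigma_0$ of places outside which $\mathcal A$ is an abelian scheme, $\gamma\in\mathcal A(\mathcal O_v[[w]])$, and $\mathcal X\to\mathcal A$ is étale off $\mathcal E$.

**Step 2: denominators of the lift.** We claim that there are integers $m_v\ge0$ such that
$$\Phi_x\in\mathcal X(\mathcal O_v[[w_v]]),\quad\text{where } w_v=w/t_v^{m_v},\qquad\text{and}\qquad \mu:=\sum_vm_v=o(h_i).\tag{5}$$
Here $t_v$ is a uniformizer. Put $\Sigma_i=\Sigma_0\cup\{v:\lambda_v(R,x)>0\}$. Proposition 8 gives $\#\Sigma_i=o(h_i)$. For $v\notin\Sigma_i$, étale lifting lets us take $m_v=0$.

For the other places, embed $\mathcal X$ in $\mathbb P^r\times B$. Let $\xi$ be the generic point of $X$. The affine coordinates $\sum_ju_{lj}w^j$ of $\Phi_\xi$ are separably algebraic over $K(X)(w)$. By Eisenstein's argument, there are $b_1,\dots,b_N\in K(X)$ such that each $u_{lj}$, $j\geq1$, is a polynomial over $\mathbb F_p$ of degree at most $j$ in them.

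(Indeed, after subtracting a sufficiently long initial segment and dividing by a power of $w$, each series satisfies an equation $y=wQ(w,y)$ with $Q$ a polynomial. Take for the $b$'s the coefficients of these segments and polynomials, and use induction on $j$.)

These identities specialize from $\xi$ to $x$. So for $v\in\Sigma_i$ we can take
$$m_v=\max\big(0,-\operatorname{ord}_vb_1(x),\dots,-\operatorname{ord}_vb_N(x)\big).$$
This makes all nonconstant coefficients integral in the variable $w_v$. Dividing the homogeneous coordinates by the coordinate of $x$ of least order then gives a point over $\mathcal O_v[[w_v]]$. Corollary 6 gives $\mu=o(h_i)$, proving (5).

**Step 3: a surface.** Let $C_x$ be the normalization of the reduced curve $f^{-1}(f(x)+C)$. It maps to $C$ by $x'\mapsto f(x')-f(x)$. The function $w$ has the fixed degree $d=\deg f\cdot\deg w$ on $C_x$.

Starting from $\mathbb P^1\times B$, blow up $m_v$ times the point over $v$ on the successive strict transforms of $\{w=0\}$. Call the resulting surface $P$. The final strict transform has self-intersection $-\mu$, and $t_v,w_v$ are local coordinates at its point over $v$.

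Let $S_1$ be the normalization of the closure of the image of $C_x$ in $P\times_B\mathcal X$. The point $x$ defines a section $\sigma\subset S_1$. By (5) and normality, $\Phi_x$ gives a morphism $\operatorname{Spec}\mathcal O_v[[w_v]]\to S_1$. We get homomorphisms
$$k[[t_v,w_v]]\to\widehat{\mathcal O}_{S_1,\sigma(v)}\to k[[t_v,w_v]]$$
whose composite is the identity. The middle ring is a two-dimensional normal domain, so the second map, being surjective, is an isomorphism. Hence $S_1\to P$ is étale along $\sigma$.

Resolve the singularities of the surface $S_1$, all of which lie off $\sigma$. We obtain a smooth projective surface $S$, mapping to $P$ and to $\mathcal X$, on which $\sigma^2=-\mu$.

**Step 4: the Hodge index theorem.** Let $F$ be the fibre class of $S\to B$, and let $N$ be the pullback of $\{0\}\times B\subset\mathbb P^1\times B$. Then $N$ is nef, and
$$N^2=F^2=\sigma\cdot N=0,\qquad N\cdot F=d,\qquad\sigma\cdot F=1.$$

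Let $H$ be the pullback to $S$ of a fixed ample divisor on $\mathcal X$. Put $e=H\cdot F$ and $u=H\cdot N/d$. Since the pullback of $L$ to $\mathcal X_K$ is big and $(x_i)$ is generic, we have $e=O(1)$ and $H\cdot\sigma=O(h_i)$.

The classes
$$\Delta=\sigma-\frac Nd,\qquad H_0=H-\frac edN-uF$$
are orthogonal to $N+F$, whose square is positive. They satisfy $\Delta^2=-\mu$ and $H_0^2=H^2-2eu\ge-2eu$. The Hodge index theorem gives
$$(H\cdot\sigma-u)^2=(\Delta\cdot H_0)^2\le2eu\mu.$$
Since $\mu=o(h_i)$, this implies first $u=O(h_i)$ and then
$$H\cdot N/d=H\cdot\sigma+o(h_i).$$

Write $\mathcal E$ as a difference of two ample divisors. Its pullback $\mathcal E_S$ is effective, and Proposition 8 yields
$$\mathcal E_S\cdot N=d\,h_R(x)+o(h_i)=o(h_i).\tag{6}$$

**Step 5: the contradiction.** Write $(D-f(x))|_C=\beta_1+\dots+\beta_\ell$ over $\bar K$, where $\ell=D\cdot C$ is fixed. Each $\beta_j$ lifts to a point of $C_x$ lying above $R$. The closure of that point in $S$ is a component of $\mathcal E_S$. As $N$ is nef, (6) shows that $w(\beta_j)$ has normalized height $o(h_i)$. Hence so does $\beta_j$.

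It follows that the class of $\sum\beta_j$ in $\operatorname{Pic}^\ell(C)$ has height $o(h_i)$. But the morphism
$$A\to\operatorname{Pic}^\ell(C),\qquad a\mapsto\mathcal O(D-a)|_C$$
is finite, because $D$ is ample and $C$ generates $A$. Therefore $h_i=h(f(x_i))=o(h_i)$, which is absurd. ∎

## 7. Proofs of the theorems

### Reduction to transcendence degree one

We may assume $A\neq0$. Let $V$ be the $k$-span of a transcendence basis of $K/k$. For a subspace $W\subset V$, let $k_W$ be the algebraic closure of $k(W)$ in $\bar K$. The fields $k_W$ and $k_{W'}$ are algebraically independent over $k_{W\cap W'}$.

By (T), each simple factor of $A_{\bar K}$ has a smallest $W$ such that it is isogenous to a variety defined over $k_W$. These finitely many subspaces are nonzero, since $A$ is traceless. Choose a hyperplane $W\subset V$ containing none of them. Then $Kk_W/k_W$ has transcendence degree one, and $A$ remains traceless.

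Density of rational points persists under this extension. So it suffices to prove Theorems A and B in transcendence degree one. For B(1), apply this to each component of the closure of $X(K)$.

### Proof of Theorem A

Take a counterexample with $\dim A$ minimal, allowing finite extensions of $K$. The set $X(K)$ is countable and dense, so it contains a generic sequence. By Proposition 9, the nonzero effective divisor $D$ is not ample. It is therefore invariant under a nonzero abelian subvariety $H\subset A_{\bar K}$.

Choose a complementary abelian subvariety $A'$, giving an isogeny $\pi:H\times A'\to A$. The inverse image of $A\setminus D$ is $H\times U$, with $U$ open in $A'$. Since $H$ is proper,
$$\pi_1(H\times U)=\pi_1(H)\times\pi_1(U)$$
over $\bar K$ [SGA1, X, 1.7]. The map $[m]$ acts on the abelian group $\pi_1(H)$ by multiplication by $m$. After composing $\pi$ with a suitable $[m]\times\mathrm{id}$, the pullback of $X$ to $H\times U$ therefore comes from an étale cover of $U$.

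Thus each component of $X\times_A(H\times A')$ has normalization $H\times X'$, where $X'\to A'$ is a normal finite separable cover.

Since $A(K)$ is finitely generated, all its points lift through $\pi$ over one finite extension of $K$. Some $X'$ therefore has a dense set of points over a finite extension. By minimality, $X'\to A'$ is étale. This contradicts Lemma 7. ∎

### Proof of Theorem B

(1) Replace $X$ by a component of the closure of $X(K)$. By Lemma 4, its image in $A$ is a coset, so we may assume $X\to A$ surjective. Work over $\bar K$, and let $X_s$ be the normalization of $A$ in the maximal separable subextension of $\bar K(X)/\bar K(A)$.

The variety $X_s$ has a dense set of points over a finite extension of $K$. By Theorem A, it is étale over $A$. Hence it is an abelian variety, by the Serre–Lang theorem.

For some $n$, the field $\bar K(X)$ lies in $\bar K(X_s)^{1/p^n}$. The latter is the function field of an abelian variety $\tilde A$ finite over $A$. Since $\tilde A$ is normal and $X$ is finite over $A$, the rational map $\tilde A\dashrightarrow X$ is a finite surjective morphism.

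(2) Again the image of $X$ is a coset. Apply Theorem A to the finite part of the Stein factorization, which is geometrically normal because $X$ is smooth. We obtain a birational morphism $\rho:X\to A'$ onto a traceless abelian variety. ∎

### Proof of Theorem C

(1) We have
$$h_Z(x)\le MN_Z^{(1)}(x)+\sum_v(\lambda_v(Z,x)-M)^+.$$
Choose $M$ by Proposition 2 with $\varepsilon/2$, and apply Proposition 1 with $\varepsilon/(2M)$. Lemma 4 gives the stated form of the exceptional set.

(2) We may assume $X(K)$ dense and $\dim X>0$. Take $\rho:X\to A'$ as above. The class $K_X$ is represented by an effective divisor whose image in $A'$ has codimension at least two. By part 1,
$$h_{K_X}(x)\le\tfrac\varepsilon2h(x)+O(1)$$
for general $x$. Proposition 2, applied to the schematic image of $D$, gives $M$ with
$$h_D(x)-N_D^{(M)}(x)\le\tfrac\varepsilon2h(x)+O(1)$$
for general $x$. Add the two inequalities. ∎

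## 8. Two complements

**Divisibility sequences.** Let $E_1,E_2$ be non-isotrivial elliptic curves over $k(B)$. Suppose $(P_1,P_2)$ is a rational point generating a dense subgroup of $E_1\times E_2$. Let $D_{nP_j}$ be the pullback of the zero section by $nP_j$. By Lemma 4, the multiples of $(P_1,P_2)$ form a generic sequence. Theorem C(1) gives
$$\deg\gcd(D_{nP_1},D_{nP_2})=o(n^2).$$

**The truncation level must depend on $\varepsilon$.** Let $A$ be a non-isotrivial elliptic curve of positive rank, and let $D=\{0\}$. Given $M$, fix $q=p^n>M$. At places of good reduction, the formal group gives $\lambda_v(D,qy)\ge q\lambda_v(D,y)$. The other places are negligible by Corollary 6. For $x=qy$ with $h(y)\to\infty$, we obtain
$$h_D(x)-N_D^{(M)}(x)\ge\Big(\frac{q-M}{q^2}-o(1)\Big)h_D(x).$$
So truncation at level one, which holds in [NWY] and [G2], fails in characteristic $p$, as does truncation at any fixed level.
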